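\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\oo}{\otimes}
\newcommand{\bS}{\overline{S}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\perf}{\operatorname{perf}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\wdim}{\operatorname{w.dim}}
\newcommand{\hgt}{\operatorname{ht}}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
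\newtheorem{prop}[equation]{Proposition}
\newtheorem{VanishingThm}[equation]{Vanishing Theorem}
\newtheorem{DilationThm}[equation]{Dilation Theorem}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Vogel's conjecture over uncountable fields]
{Vogel's conjecture for algebras of finite weak dimension over uncountable fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countably generated algebra of finite weak dimension over
an uncountable field is $K$-regular, and that its Waldhausen Nil groups
vanish in every degree. The algebra need not be commutative, Noetherian or
coherent. This establishes a conjecture of Vogel for such algebras. The
same result holds over Noetherian ground rings of finite Krull dimension
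with uncountable residue fields, in any characteristic. The method also
gives a new proof of Gubeladze's nilpotence conjecture and extends it to
monoids which are not cancellative.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Lambda$ be an associative ring and $M$ a $\Lambda$-bimodule which is
flat as a left module. The tensor algebra $T_\Lambda(M)$ retracts onto
$\Lambda$, so its $K$-groups split:
\[
K_{n+1}(T_\Lambda(M))=K_{n+1}(\Lambda)\oplus\Nil_n(\Lambda;M).
\]
The second summand is Waldhausen's (reduced) \emph{Nil group}. For
$M=\Lambda$ it is Bass' group $NK_{n+1}(\Lambda)$. For other bimodules it
is the obstruction to a Mayer-Vietoris sequence for amalgamated free
products.

Our main result says that over a ground ring such as $\C$, a bound on the
flat dimension of modules is enough to make all of these groups vanish.

\begin{VanishingThm}\label{intro-main}
Let $k$ be a commutative Noetherian ring of finite Krull dimension whose
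residue fields are uncountable. Let $\Lambda$ be a countably generated
associative $k$-algebra of finite weak dimension. Then
\[
\Nil_n(\Lambda;M)=0
\]
for every $n\in\Z$ and every $k$-central $\Lambda$-bimodule $M$ which is
flat as a left module. Moreover, $\Lambda$ is $K$-regular.
\end{VanishingThm}

Here the \emph{weak dimension} $\wdim\Lambda$ is the supremum of the flat
dimensions of all $\Lambda$-modules; it is at most the global dimension.
A ring $\Lambda$ is \emph{$K$-regular} if
$K_*(\Lambda)\cong K_*(\Lambda[x_1,\dots,x_r])$ for every $r$. In that case
$K_*(\Lambda)$ agrees with homotopy $K$-theory $KH_*(\Lambda)$
\cite{WeibelKH}. Thus Theorem \ref{intro-main} applies to every finitely
generated complex algebra of finite global dimension.

Quillen proved that regular Noetherian rings are $K$-regular
\cite{Quillen}. Waldhausen proved that the Nil groups of a regular coherent
ring vanish in degrees $n\ge0$ \cite{Waldhausen}, and his theorem has been
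extended by Bartels and L\"uck \cite{BartelsLuck} and by Burklund and Levy
\cite{BL}. These proofs use d\'evissage in the abelian category of finitely
presented modules, which is why they need coherence. Even when such an
abelian category is available, low degrees are a separate problem: Efimov
has shown that the theorem of the heart can fail for $K_{-3}$
\cite{Efimov}.

Coherence is hard to check, and it is destroyed by polynomial extensions
and by amalgamated products. Around 1990, Vogel introduced a notion of
regularity which does not require it, and which holds for all rings of
finite weak dimension \cite{Vogel}. \emph{Vogel's conjecture} asserts that
$\Nil_n(\Lambda;M)=0$ whenever $\Lambda$ is regular in his sense and $M$ is
left flat; see \cite[Section 4]{Bihler}. Theorem \ref{intro-main} proves
the conjecture for the algebras and bimodules in its statement. It does not
settle the conjecture in general; see Remark \ref{rem:limits}.

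\begin{cor}\label{intro-MV}
Let $\Lambda$ be as in Theorem \ref{intro-main}. Let $\Gamma_1$ and
$\Gamma_2$ be $k$-algebras containing $\Lambda$ as a bimodule direct
summand, with $\Gamma_i/\Lambda$ flat as a left $\Lambda$-module. Then there
is a long exact sequence, with $n$ ranging over $\Z$:
\[
\cdots\to K_n(\Lambda)\to K_n(\Gamma_1)\oplus K_n(\Gamma_2)\to
K_n(\Gamma_1\ast_\Lambda\Gamma_2)\to K_{n-1}(\Lambda)\to\cdots.
\]
\end{cor}

Our starting point was the Dilation Theorem of Corti\~nas, Haesemeyer,
Walker and Weibel \cite{chww}, which settled a conjecture of Gubeladze
\cite{Gu05}. Let $A$ be a commutative monoid and $\fc=(c_1,c_2,\dots)$ a
sequence of integers $\ge2$. Write $A^\fc$ for the direct limit of $A$ along
the dilations $\theta_{c_i}(a)=a^{c_i}$. Their theorem identifies
$K_*(\Lambda[A^\fc])$ with $KH_*(\Lambda[A^\fc])$ when $\Lambda$ is suitably
regular and $A$ is partially cancellative and torsionfree. It is proved by
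$cdh$ descent and trace methods. We show that $\Lambda[A^\fc]$ has finite
weak dimension when $\Lambda$ does and $A$ is finitely generated, with no
cancellation hypothesis. This makes the Dilation Theorem an instance of the
vanishing of Nil groups.

\begin{DilationThm}\label{intro-dilation}
Let $\Lambda$ be either
\begin{enumerate}
\item[a)] an algebra as in Theorem \ref{intro-main}; or
\item[b)] a commutative regular Noetherian ring of finite Krull dimension.
\end{enumerate}
Let $A$ be a commutative monoid, and assume that the torsion elements of
its residue groups have orders invertible in $\Lambda$. Then
$\Lambda[A^\fc]$ is $K$-regular for every $\fc$. In particular,
\[
\varinjlim\nolimits_{\theta_c}K_*(\Lambda[A])\cong
\varinjlim\nolimits_{\theta_c}KH_*(\Lambda[A]).
\]
\end{DilationThm}

Residue groups are defined at the end of this introduction. The assumption
on them is empty if $\Lambda$ contains $\Q$, and it holds for all the
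monoids considered in \cite{chww}. If $A$ is cancellative and torsionfree,
with no nontrivial units, then $KH_*(\Lambda[A])=K_*(\Lambda)$, and we
recover Gubeladze's statement.

The proofs proceed in four steps.

\noindent{\bf Step 1.} We show that the Nil groups of any ring of weak
dimension $w$ vanish in degrees $\ge w+3$. By Land and Tamme \cite{LT}, they
are the relative $K$-groups of a coconnective extension of $\Lambda$. In
Section \ref{sec:K0} we prove that a sufficiently coconnective extension has
the same $K_0$ as $\Lambda$. In Section \ref{sec:filtered} we reduce to that
case, lowering the degree by one while raising the coconnectivity by one.
For categories with a bounded $t$-structure, such an exchange between degree
and coconnectivity appears in \cite{Efimov}. The category of filtered
modules that we use is related to constructions in \cite{KL}, \cite{Raptis}
and \cite{LT}.

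\noindent{\bf Step 2.} Adjoining a variable and inverting the monic
polynomials embeds each Nil group in a Nil group of the next degree
(Section \ref{sec:monic}). So all Nil groups vanish if the weak dimension
stays bounded when this operation is repeated. Transcendental elements were
used to pass between degrees in the work on Bass' question
\cite{chww-NK}, \cite{Gu09}.

\noindent{\bf Step 3.} In general the operation in Step 2 does increase the
weak dimension. In Section \ref{sec:uncountable} we prove that the total
increase is at most $\dim k$ under the hypotheses of Theorem
\ref{intro-main}. The counting argument is of the kind introduced by Amitsur
\cite{Amitsur}; compare Bell's theorem \cite{Bell} on the Noetherian
property under extension of scalars.

\noindent{\bf Step 4.} In Section \ref{sec:monoids} we bound the weak
dimension of dilated monoid rings. This is an analogue of the theorem of
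Bhatt and Scholze that perfections of finitely generated algebras over a
perfect field have finite global dimension \cite{BS}. The results stated
above are deduced in Section \ref{sec:main}.

\medskip
\noindent{\bf Some notation:} Rings are unital, and modules are right
modules unless we say otherwise. We write $K$ for nonconnective $K$-theory
of small stable $\infty$-categories. It is invariant under idempotent
completion, commutes with filtered colimits, and takes Verdier quotients to
cofibers \cite{BGT}. For a dg ring or an $E_1$-ring spectrum $S$, we write
$D(S)$ for its category of modules, $\perf(S)$ for the perfect ones, and
$K(S)$ for $K(\perf(S))$. Mapping spectra are denoted by $\hom$. Grading is
homological, and $N\in D_{\le n}$ means that $\pi_iN=0$ for $i>n$. Tensor
products in Sections \ref{sec:K0} and \ref{sec:filtered} are derived.

\noindent{\bf Monoid terminology:} Following \cite{chww}, a \emph{monoid}
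$A$ is commutative, is written multiplicatively and has an absorbing element
$0$. This element is identified with zero in $\Lambda[A]$. An unpointed
monoid $G$ is treated by adjoining a zero to form $G_+$. A \emph{prime} of
$A$ is an ideal $\fp$ containing $0$ whose complement is an unpointed
submonoid. The \emph{residue group} at $\fp$ is the group completion of
$A\setminus\fp$. A finitely generated monoid has finitely many primes,
because a prime is determined by the generators that it contains.

\section{$K_0$ of coconnective extensions}\label{sec:K0}

In this section and the next, $R$ is an ordinary associative ring.

\begin{defn}\label{def:level}
An \emph{extension} of $R$ is an $E_1$-ring spectrum $S$ with ring maps
$R\to S\to R$ whose composition is the identity. We write $\bS$ for the
cofiber of $R\to S$, which is an $R$-bimodule, and $\tK(S)$ for the cofiber
of $K(R)\to K(S)$. Thus $K_n(S)=K_n(R)\oplus\tK_n(S)$.

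Given $j\ge1$, we say that $S$ has \emph{level $j$} if
$N\oo_R\bS\in D_{\le -j}$ for every $N\in D(R)$ which lies in $D_{\le0}$.
\end{defn}

\begin{ex}\label{ex:squarezero}
If $M$ is a left flat $R$-bimodule, the trivial square-zero extension
$R\oplus M[-1]$ has level $1$. By \cite[Theorem D]{LT}, $K$-theory takes the
square formed by $R\oplus M[-1]$, two copies of $R$, and $T_R(M)$ to a
homotopy cartesian square. Hence for all $n\in\Z$ we have
\[
\Nil_n(R;M)\cong\tK_n(R\oplus M[-1]).
\]
\end{ex}

This section is devoted to the following statement.

\begin{prop}\label{prop:K0}
If $\wdim R\le w$ and $S$ is an extension of $R$ of level $j\ge w+4$, then
$\tK_0(S)=0$.
\end{prop}

For an $S$-module $X$, put $X_R=X\oo_SR$.

\begin{lem}\label{lem:nakayama}
Let $S$ have level $j$, and let $X$ be a perfect $S$-module. If
$X_R\in D_{\le b}$, then the cofiber of $X\to X_R$ lies in $D_{\le b-j+1}$.
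If $X_R=0$, then $X=0$.
\end{lem}

\begin{proof}
We may assume that $X\ne0$. Since $S\in D_{\le0}$ and $X$ is perfect, there
is a largest $m$ with $\pi_mX\ne0$. Compute $X_R$ by the bar construction
relative to $R$. Its skeleta give the cofiber $Z$ of $X\to X_R$ an exhaustive
filtration with quotients
\[
X\oo_R\bS^{\oo_R s}[s]\in D_{\le m-s(j-1)},\qquad s\ge1.
\]
Hence $Z\in D_{\le m-j+1}$. In particular $\pi_{m+1}Z=0$, so $\pi_mX$ injects
into $\pi_mX_R$. Therefore $X_R\ne0$ and $m\le b$.
\end{proof}

We say that a perfect $R$-module has \emph{amplitude in $[a,b]$} if it is
represented by a complex of finitely generated projective modules in degrees
$a,\dots,b$. When $R$ is not coherent, the truncations of a perfect module
need not be perfect. The next lemma is our replacement for them.

\begin{lem}\label{lem:cut}
Suppose that $\wdim R\le w$, and that $P\in\perf(R)$ has amplitude in
$[a,b]$. Put $c=b-w-2$, and assume that $a\le c$. Then there is a map
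$V\to P$ in $\perf(R)$ such that $V$ has amplitude in $[c,b]$ and the cofiber
has amplitude in $[a,b-1]$.
\end{lem}

\begin{proof}
Let $P'$ be the subcomplex of $P$ formed by the terms of degree $\le c$, and
put $P''=P/P'$. Then $P$ is the cofiber of a map $P''[-1]\to P'$. This map
factors through $B[c]$, where $B$ is the image of $P_{c+1}\to P_c$. Choose a
resolution
\[
0\to F_w\to\dots\to F_0\to B\to0
\]
with $F_w$ flat and $F_i$ free for $i<w$. The map $P''[-1]\to B[c]$ lifts to
a chain map $P''[-1]\to F[c]$, with components $P_{c+i+1}\to F_i$.

The component $P_{b-1}\to F_w$ factors through the finitely presented module
$P_{b-1}/dP_b$. Because $F_w$ is flat, the map from this module factors
through a finitely generated free module $Q_w$. For $i=w-1,\dots,0$ in turn,
choose a finitely generated free summand $Q_i$ of $F_i$ containing the images
of $Q_{i+1}$ and $P_{c+i+1}$. We obtain a complex $Q$ in degrees $0,\dots,w$
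and a factorization
\[
P''[-1]\to Q[c]\to P'.
\]
Let $V$ be the cofiber of the first map; it has amplitude in $[c,b]$. The
cofiber of the induced map $V\to P$ is that of $Q[c]\to P'$, and has
amplitude in $[a,c+w+1]=[a,b-1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K0}]
Let $X$ be a perfect $S$-module, with $X_R$ of amplitude in $[a,b]$. We show
by induction on $b-a$ that $[X]$ comes from $K_0(R)$. Put $c=b-w-2$.

By Lemma \ref{lem:nakayama}, the cofiber of $X\to X_R$ lies in $D_{\le c-1}$.
So if $V\in\perf(R)$ has amplitude in $[c,b]$, then any map $g:V\to X_R$ lifts
to an $R$-linear map $V\to X$. The adjoint $\tilde g:V\oo_RS\to X$ becomes $g$
after applying $-\oo_SR$.

If $a\ge c$, take $g$ to be the identity of $X_R$. The cofiber of $\tilde g$
is then zero by Lemma \ref{lem:nakayama}, so $X\simeq X_R\oo_RS$. If $a<c$,
take $g$ from Lemma \ref{lem:cut}, and let $X'$ be the cofiber of $\tilde g$.
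Then $[X]=[V\oo_RS]+[X']$, and $X'_R$ has amplitude in $[a,b-1]$.
\end{proof}

\section{Filtered modules}\label{sec:filtered}

Fix an extension $S$ of $R$ of level $j$. We shall build $\tK(S)$ out of the
suspensions of spectra $\tK(S_r)$, where the $S_r$ are extensions of the same
ring $R$, of level $j+1$.

Let $\cE$ be the stable $\infty$-category of diagrams
$Y^0\leftarrow Y^1\leftarrow\cdots$ in $\perf(S)$, together with objects
$P^a\in\perf(R)$ and equivalences $Y^a/Y^{a+1}\simeq P^a\oo_RS$ for $a\ge0$.
We require $Y^a$ and $P^a$ to be zero for large $a$. In other words, $\cE$ is
the fiber product of finitely filtered perfect $S$-modules and graded perfect
$R$-modules over graded perfect $S$-modules.

For $P\in\perf(R)$, let $P\{a\}$ be the object with $Y^i=P\oo_RS$ for $i\le a$
and $Y^i=0$ for $i>a$, whose only nonzero graded piece is $P^a=P$. From the
definition of $\cE$ as a fiber product we get
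\begin{equation}\label{eq:homs}
\hom(P\{a\},Q\{b\})\simeq
\begin{cases}
\hom_R(P,Q\oo_RS)& a<b,\\
\hom_R(P,Q)& a=b,\\
0& a>b.
\end{cases}
\end{equation}
Every object of $\cE$ is a finite iterated extension of the objects
$P^a\{a\}$. So $\cE$ has a semiorthogonal decomposition into copies of
$\perf(R)$, and the functors $P\mapsto P\{a\}$ induce an equivalence
\begin{equation}\label{eq:KE}
\bigoplus\nolimits_{a\ge0}K(R)\simeq K(\cE).
\end{equation}

For $a\ge1$, the identity of $P\oo_RS$ defines a natural map
$P\{a-1\}\to P\{a\}$. Let $C_a(P)$ be its cofiber. Let $\cA_r$ be the thick
subcategory of $\cE$ generated by $C_1(R),\dots,C_r(R)$, with $\cA_0=0$, and
put $\cA=\bigcup\cA_r$. We use the same notation $N\{a\}$ and $C_a(N)$ for the
colimit-preserving extensions $D(R)\to\Ind(\cE)$.

\begin{lem}\label{lem:quotient}
The functor $Y\mapsto Y^0$ identifies $\perf(S)$ with the idempotent
completion of $\cE/\cA$.
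\end{lem}

\begin{proof}
The functor kills $\cA$. It takes $R\{0\}$, which generates $\cE/\cA$, to $S$.
Let $R\{\infty\}$ be the colimit of the $R\{b\}$ in $\Ind(\cE)$. By
\eqref{eq:homs}, $\hom(R\{a\},R\{\infty\})\simeq S$ compatibly for all $a$, so
$R\{\infty\}$ is right orthogonal to $\cA$. The cofiber of
$R\{0\}\to R\{\infty\}$ lies in $\Ind(\cA)$. Therefore the endomorphism
spectrum of $R\{0\}$ in $\cE/\cA$ is $\hom(R\{0\},R\{\infty\})$, and the
functor maps this to $S$ by an equivalence.
\end{proof}

For $r\ge1$, let $S_r$ be the endomorphism ring of $C_r(R)$ in
$\cE/\cA_{r-1}$. Then $\perf(S_r)$ is the idempotent completion of
$\cA_r/\cA_{r-1}$, and the functor $C_r$ gives a ring map $R\to S_r$.

\begin{prop}\label{prop:level}
Each $S_r$ is an extension of $R$ of level $j+1$.
\end{prop}

\begin{proof}
Define colimit-preserving functors from $\Ind(\cE)$ to $D(R)$ by
\[
G_a=\hom(R\{a\},-),\qquad H_a=\hom(C_a(R),-).
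\]
Then $H_a$ is right adjoint to $C_a$, and it is the fiber of
$G_a\to G_{a-1}$. By \eqref{eq:homs},
\begin{equation}\label{eq:G}
G_iC_i(N)\simeq N,\qquad G_{i-1}C_i(N)\simeq N\oo_R\bS,\qquad
G_aC_i(N)=0\ \text{ for }a\ne i,i-1.
\end{equation}
It follows that $H_{i+1}C_i(N)\simeq N[-1]$, that
$H_{i-1}C_i(N)\simeq N\oo_R\bS$, and that $H_aC_i=0$ for $|a-i|>1$. The unit
$N\to H_iC_i(N)$ is a section of the map to $G_iC_i(N)$, so its cofiber is
$N\oo_R\bS[-1]$.

Let $L$ be the localization of $\Ind(\cE)$ with kernel $\Ind(\cA_{r-1})$. It
preserves colimits, and $N\oo_RS_r\simeq H_rLC_r(N)$. By \eqref{eq:G}, $G_r$
vanishes on $\Ind(\cA_{r-1})$, so $G_rLC_r(N)\simeq N$. Also
$G_{r-1}L\simeq G_0L$, since $H_aL=0$ for $1\le a<r$. We get a fiber sequence
\[
N\oo_RS_r\to N\to G_0LC_r(N)
\]
whose first map is left inverse to the unit. Hence
$N\oo_R\bS_r\simeq G_0LC_r(N)[-1]$. To bound the level, we must show that
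\begin{equation}\label{eq:claim}
G_0LC_r(N)\in D_{\le-j}\qquad\text{for }N\in D_{\le0}.
\end{equation}

For $r=1$ the functor $L$ is the identity, and \eqref{eq:claim} follows from
\eqref{eq:G}. For $r>1$, define $C:D(R)^{r-1}\to\Ind(\cE)$ by
$C(W)=\bigoplus_{a<r}C_a(W_a)$. Its right adjoint is $H=(H_1,\dots,H_{r-1})$.
Let $T(W)$ be the cofiber of the unit $W\to HC(W)$. With the convention
$W_0=W_r=0$, the formulas above give
\[
T(W)_a\simeq W_{a-1}[-1]\oplus(W_a\oo_R\bS)[-1]\oplus(W_{a+1}\oo_R\bS).
\]
Since $j\ge1$, the functor $T$ takes $D_{\le n}$ into $D_{\le n-1}$.

Put $Y_0=C_r(N)$, and let $Y_{s+1}$ be the cofiber of the counit
$CH(Y_s)\to Y_s$. After applying $H$, the counit has a section given by the
unit. Hence $H(Y_s)\to H(Y_{s+1})$ is null and $H(Y_{s+1})\simeq TH(Y_s)[1]$.
The first fact shows that $H$ vanishes on $\colim Y_s$, so this colimit is
$LC_r(N)$. Since $H(Y_0)\in D_{\le-1}$, the second shows that
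$H(Y_s)\in D_{\le-1}$ for every $s$.

By \eqref{eq:G}, $G_0(Y_0)=0$ and the cofiber of $G_0(Y_s)\to G_0(Y_{s+1})$ is
\[
G_0CH(Y_s)[1]\simeq H_1(Y_s)\oo_R\bS\,[1]\in D_{\le-j}.
\]
Passing to the colimit proves \eqref{eq:claim}.

It remains to produce a retraction $S_r\to R$. The construction of $S_r$ is
natural in the ring $S$ under $R$, so $S\to R$ induces a map $S_r\to R_r$
under $R$. The trivial extension $R$ has every level. By what we have just
shown, the cofiber of $R\to R_r$ lies in $D_{\le n}$ for all $n$, and so
$R\simeq R_r$.
\end{proof}

\begin{lem}\label{lem:shift}
If $\tK_{n-1}(S_r)=0$ for all $r\ge1$, then $\tK_n(S)=0$.
\end{lem}

\begin{proof}
Let $\Phi_r$ be the cofiber of the map $\bigoplus_{a=1}^rK(R)\to K(\cA_r)$
induced by $C_1,\dots,C_r$. There are cofiber sequences
$\Phi_{r-1}\to\Phi_r\to\tK(S_r)$. Thus $\pi_{n-1}\Phi_r=0$ for all $r$, and
$\Phi=\colim\Phi_r$ satisfies $\pi_{n-1}\Phi=0$.

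Let $\Psi$ be the cofiber of the map $K(R)\to K(\cE)$ induced by
$P\mapsto P\{0\}$. By \eqref{eq:KE} and additivity, the composition
\[
\bigoplus\nolimits_{a\ge1}K(R)\to K(\cA)\to\Psi
\]
is an equivalence. The cofiber of the first map is $\Phi$, and by Lemma
\ref{lem:quotient} the cofiber of the second is $\tK(S)$. Hence
$\tK(S)\simeq\Phi[1]$.
\end{proof}

\begin{prop}\label{prop:high}
Suppose that $\wdim R\le w$, and let $S$ be an extension of $R$ of level $j$.
Then $\tK_n(S)=0$ whenever $n\ge0$ and $n+j\ge w+4$.
\end{prop}

\begin{proof}
We use induction on $n$, for all $S$ and $j$ at once. The case $n=0$ is
Proposition \ref{prop:K0}. The inductive step follows from Proposition
\ref{prop:level} and Lemma \ref{lem:shift}.
\end{proof}

We make no attempt to optimize this range. All that matters below is that it
depends on $R$ only through $w$.

\section{Inverting monic polynomials}\label{sec:monic}

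For a commutative ring $k$, let $k\langle t\rangle$ be the localization of
$k[t]$ at the set of monic polynomials. Put $k^{(0)}=k$ and
$k^{(m+1)}=k^{(m)}\langle t\rangle$, using a new variable each time. If $k$ is
a field, then $k^{(m)}$ is the field of rational functions in $m$ variables.
For a $k$-module or a dg $k$-algebra $S$, write $S^{(m)}=S\oo_kk^{(m)}$.

The following lemma is a form of Bass' Fundamental Theorem.

\begin{lem}\label{lem:bass}
For every dg $k$-algebra $S$ and every $n\in\Z$, there is an injection
$K_n(S)\to K_{n+1}(S^{(1)})$ which is natural in $S$.
\end{lem}

\begin{proof}
The map is multiplication by $\{t\}\in K_1(\Z[t,t^{-1}])$. Let
$\cT\subset\perf(S[t])$ be the thick subcategory generated by the modules
$S[t]/(f)$, for $f\in k[t]$ monic. Up to idempotent completion, the quotient
$\perf(S[t])/\cT$ is $\perf(S^{(1)})$. Each $S[t]/(f)$ is free of finite rank
over $S$, so restriction of scalars takes $\cT$ to $\perf(S)$. This gives maps
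\[
K_{n+1}(S^{(1)})\xrightarrow{\ \partial\ }K_n(\cT)\longrightarrow K_n(S).
\]
In the localization sequence for $\Z[t]\to\Z[t,t^{-1}]$, the boundary of
$\{t\}$ is the class of $\Z[t]/(t)$, up to sign. Boundary maps are compatible
with products, so the displayed composition takes $\{t\}\cdot x$ to $\pm x$.
\end{proof}

\begin{defn}\label{def:bounded}
A $k$-algebra $\Lambda$ is \emph{generically bounded} if there is an integer
$w$ such that $\wdim\Lambda^{(m)}\le w$ for all $m\ge0$.
\end{defn}

\begin{ex}\label{ex:regular}
Let $k$ be Noetherian of finite Krull dimension $d$. A prime of $k[t]$ of
height $d+1$ lies over a maximal ideal $\fm$ and strictly contains $\fm[t]$,
so it contains a monic polynomial. Thus $\dim k^{(m)}\le d$ for all $m$. If $k$
is also regular, then so is each $k^{(m)}$, and $k$ is generically bounded as
an algebra over itself.
\end{ex}

\begin{prop}\label{prop:criterion}
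Let $\Lambda$ be a generically bounded $k$-algebra. Then $\Nil_n(\Lambda;M)=0$
for all $n\in\Z$ and all left flat, $k$-central bimodules $M$. Moreover,
$\Lambda$ is $K$-regular.
\end{prop}

\begin{proof}
Since $M$ is $k$-central, $S=\Lambda\oplus M[-1]$ is a dg $k$-algebra. The
bimodule $M^{(m)}$ is left flat over $\Lambda^{(m)}$, so $S^{(m)}$ is an
extension of $\Lambda^{(m)}$ of level $1$. Example \ref{ex:squarezero} and $m$
applications of Lemma \ref{lem:bass} give an injection
\[
\Nil_n(\Lambda;M)\cong\tK_n(S)\longrightarrow\tK_{n+m}(S^{(m)}).
\]
With $w$ as in Definition \ref{def:bounded}, the target vanishes for
$m\ge w+3-n$, by Proposition \ref{prop:high}.

Taking $M=\Lambda$ gives $K_*(\Lambda)\cong K_*(\Lambda[x])$. For any ring $R$
we have $\wdim R[x]\le\wdim R+1$, so $\Lambda[x]$ is again generically bounded.
By induction on the number of variables, $\Lambda$ is $K$-regular.
\end{proof}

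\section{Weak dimension and uncountable residue fields}\label{sec:uncountable}

We now show that the algebras of Theorem \ref{intro-main} are generically
bounded. Over a commutative Noetherian ring, a countably generated module is
the union of a sequence of Noetherian submodules. Hence its submodules are
countably generated, and it has only countably many associated primes.

\begin{thm}\label{thm:generic}
Let $(k,\fm)$ be a commutative Noetherian local ring with uncountable residue
field, and let $\Lambda$ be a countably generated $k$-algebra. Then
\[
\wdim\bigl(\Lambda\oo_kk[t]_{\fm[t]}\bigr)\le\wdim\Lambda.
\]
\end{thm}

Fix an uncountable set $\Sigma\subset k$ whose elements have distinct images in
$k/\fm$.

\begin{lem}\label{lem:divisible}
Let $T$ be a countably generated $k[t]$-module. If $T=(t-c)T$ for uncountably
many $c\in\Sigma$, then $T_{\fm[t]}=0$.
\end{lem}

\begin{proof}
Given $x\in T$, write $x=(t-c)x_c$ for uncountably many $c\in\Sigma$. Since $T$
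is a countable union of finitely generated submodules, one of them, say $N$,
contains $x_c$ for infinitely many $c$. It also contains $x$.

Put $U=N_{\fm[t]}$, and suppose that $x$ is nonzero in $U$. By Krull's
intersection theorem, there is an $e\ge0$ such that $x$ lies in $\fm^eU$ but
not in $\fm^{e+1}U$. Each $t-c$ is a unit of $k[t]_{\fm[t]}$, so the elements
$x_c\in N$ also map into $\fm^eU$.

Let $N'$ be the intersection of $\fm^eU/\fm^{e+1}U$ with the image of $N$ in
$U/\fm^{e+1}U$. It is a finitely generated torsionfree module over
$(k/\fm)[t]$, and is therefore free. The image of $x$ is a nonzero element of
$N'$ which is divisible by infinitely many distinct monic linear polynomials.
This is impossible in a free module. So $x$ is zero in $U$, and hence in
$T_{\fm[t]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
We may assume that $w=\wdim\Lambda$ is finite. Let $X$ be a finitely generated
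right $\Lambda[t]$-module, let $Y$ be a finitely generated left
$\Lambda[t]$-module, and put
\[
T=\Tor_{w+1}^{\Lambda[t]}(X,Y).
\]
Because $\Tor$ commutes with filtered colimits and central localization, it is
enough to prove that $T_{\fm[t]}=0$.

The algebra $\Lambda$ is countably generated as a $k$-module, so $X$ and $Y$
are countably generated over $k[t]$. Since submodules inherit this property,
$X$ has a resolution $F$ by free $\Lambda[t]$-modules of countable rank. Hence
$T$ is countably generated over $k[t]$.

Differences of distinct elements of $\Sigma$ are units, so a prime of $k[t]$
contains $t-c$ for at most one $c\in\Sigma$. The $k[t]$-module $X\oplus Y$ has
countably many associated primes. Thus $t-c$ is a nonzerodivisor on both $X$
and $Y$ for all but countably many $c\in\Sigma$.

Fix such a $c$, and write $X_c$, $Y_c$ and $F_c$ for the reductions modulo
$t-c$. Then $F_c$ is a free $\Lambda$-resolution of $X_c$, and there is a short
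exact sequence of complexes
\[
0\to F\oo_{\Lambda[t]}Y\xrightarrow{\,t-c\,}F\oo_{\Lambda[t]}Y\to
F_c\oo_\Lambda Y_c\to0.
\]
Its homology sequence embeds $T/(t-c)T$ in $\Tor_{w+1}^\Lambda(X_c,Y_c)$, which
is zero. Now Lemma \ref{lem:divisible} applies.
\end{proof}

\begin{cor}\label{cor:bounded}
Let $k$ and $\Lambda$ be as in Theorem \ref{intro-main}. Then
\[
\wdim\Lambda^{(m)}\le\wdim\Lambda+\dim k\qquad\text{for all }m\ge0.
\]
In particular, $\Lambda$ is generically bounded.
\end{cor}

\begin{proof}
Put $w=\wdim\Lambda$. Weak dimension can be computed locally over a central
subring, and $\dim k^{(m)}\le\dim k$ by Example \ref{ex:regular}. So it is
enough to show that
\begin{equation}\label{eq:height}
\wdim(\Lambda^{(m)})_\fp\le w+\hgt\fp\qquad
\text{for every prime $\fp$ of $k^{(m)}$}.
\end{equation}
This is clear for $m=0$. Assume it for $k'=k^{(m)}$ and
$\Lambda'=\Lambda^{(m)}$. The ring $k'$ is Noetherian with uncountable residue
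fields, and $\Lambda'$ is a countably generated $k'$-algebra.

Let $\fq$ be a prime of $k'[t]$, lying over $\fp$. If $\fq=\fp[t]$, then
$\hgt\fq\ge\hgt\fp$, and Theorem \ref{thm:generic} gives
$\wdim\Lambda'[t]_\fq\le\wdim\Lambda'_\fp$. Otherwise $\hgt\fq\ge\hgt\fp+1$,
while
\[
\wdim\Lambda'[t]_\fq\le\wdim\Lambda'_\fp[t]\le\wdim\Lambda'_\fp+1.
\]
In both cases $\wdim\Lambda'[t]_\fq\le w+\hgt\fq$. Since $k^{(m+1)}$ is a
localization of $k'[t]$, this proves \eqref{eq:height} for $m+1$.
\end{proof}

\section{Dilated monoid rings}\label{sec:monoids}

In this section $A$ is a finitely generated monoid. We fix a subring $Z$ of
$\Q$ in which the orders of the torsion subgroups of all residue groups of $A$
are invertible.

\begin{thm}\label{thm:monoid}
There is an integer $\ell(A)$ such that
\[
\wdim\Lambda[A^\fc]\le\wdim\Lambda+\ell(A)
\]
for every $Z$-algebra $\Lambda$ and every sequence $\fc$.
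\end{thm}

We need two lemmas. The first gives a fixed annihilator for the high $\Tor$
groups of $\Lambda[A]$.

\begin{lem}\label{lem:annihilator}
Let $f\in A$ be such that $A[1/f]=G_+$ for a residue group $G$, and let $d$ be
the rank of $G$. There is an integer $s$ with the following property. If
$\Lambda$ is a $Z$-algebra with $\wdim\Lambda\le w$, then $f^{2s}$ annihilates
$\Tor_i^{\Lambda[A]}(X,Y)$ for all modules $X,Y$ and all $i>w+d$.
\end{lem}

\begin{proof}
Put $B=Z[A]$ and $B^e=B\oo_ZB$; these are Noetherian rings. Choose an exact
sequence of finitely generated $B^e$-modules
\begin{equation}\label{eq:bimodule}
0\to\Omega\to P_{d-1}\to\dots\to P_0\to B\to0
\end{equation}
with the $P_i$ free. The order of the torsion subgroup of $G$ is a unit in $Z$,
so $B[1/f]=Z[G]$ has projective dimension $d$ over its enveloping algebra. Thus
$\Omega$ becomes projective when $f\oo f$ is inverted. For some $s$,
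multiplication by $f^s\oo f^s$ on $\Omega$ therefore factors through a free
$B^e$-module.

The sequence \eqref{eq:bimodule} is split as a sequence of left $B$-modules.
Applying $X\oo_B-$ gives an exact sequence of $\Lambda[A]$-modules ending in
$X$, on which $B^e$ acts by $\Lambda[A]$-linear maps. The module
$X\oo_BB^e=X\oo_\Lambda\Lambda[A]$ has flat dimension at most $w$. So for
$i>w+d$, dimension shifting gives a $B^e$-linear injection
\[
\Tor_i^{\Lambda[A]}(X,Y)\longrightarrow
\Tor_{i-d}^{\Lambda[A]}(X\oo_B\Omega,Y).
\]
The element $f^s\oo f^s$ acts on the source as $f^{2s}$. It acts on the target
as zero, by the choice of $s$ and because $i-d>w$.
\end{proof}

For $f\in A$ and $n\ge0$, let $f_n\in A^\fc$ be the image of $f$ from the
$n$-th copy of $A$ in the direct system. Thus $f_{n-1}=f_n^{c_n}$. Put
$g_n=f_n^{c_n-1}$, so that $f_{n-1}=g_nf_n$.

\begin{lem}\label{lem:flat}
Let $\Gamma=\Lambda[A^\fc]$, and let $I=\bigcup_nf_n\Gamma$. The maps
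$f_n:\Gamma\to I$ induce an isomorphism of bimodules
\[
\colim\bigl(\Gamma\xrightarrow{\,g_1\,}\Gamma\xrightarrow{\,g_2\,}
\Gamma\to\cdots\bigr)\cong I.
\]
In particular, $I$ is flat on each side. Moreover,
$\Gamma/I=\Lambda[(A/fA)^\fc]$.
\end{lem}

\begin{proof}
Surjectivity and the description of $\Gamma/I$ are clear. For injectivity we
show that $g_{n+1}$ kills the kernel of multiplication by $f_n$. This kernel is
spanned over $\Lambda$ by the differences $a-b$ of elements of $A^\fc$,
possibly zero, such that $af_n=bf_n$.

Such a relation comes from a relation $\alpha f^q=\beta f^q$ in some copy of
$A$, with $q\ge1$. Then $\alpha^Nf^q=\beta^Nf^q$ for every $N\ge1$. Since $a$
and $b$ are represented in the later copies of $A$ by $\alpha^N$ and $\beta^N$
for suitable $N$, we get $af_l^q=bf_l^q$ for all large $l$. When $l$ is large,
$f_l^q$ divides $f_{n+1}$, and hence $g_{n+1}$. Thus $(a-b)g_{n+1}=0$.
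\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monoid}]
We use induction on the number of primes of $A$. If there are none, then
$A=\{0\}$, the ring $\Lambda[A^\fc]$ is zero, and we take $\ell(A)=0$.

Collapsing the ideal of nilpotent elements changes neither $A^\fc$, nor the
primes, nor the residue groups. So we may assume that $0$ is the only nilpotent
element of $A$. Let $\fp$ be a minimal prime, with residue group $G$ of rank
$d$, and let $f$ be the product of those generators of $A$ which are not in
$\fp$. If $a\in\fp$, the minimality of $\fp$ implies that $af$ is nilpotent,
and so $af=0$. Therefore $A[1/f]=G_+$.

We may assume that $w=\wdim\Lambda$ is finite. Let $\Gamma$ and $I$ be as in
Lemma \ref{lem:flat}, and let $X$ and $Y$ be right and left $\Gamma$-modules.
The group $\Tor_i^\Gamma(X,Y)$ is the direct limit of the corresponding groups
over the successive copies of $\Lambda[A]$. Suppose that $i>w+d$. By Lemma
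\ref{lem:annihilator}, each of its elements is killed by $f_l^{2s}$ for all
large $l$, and hence by every $g_n$. By Lemma \ref{lem:flat},
\[
\Tor_i^\Gamma(X\oo_\Gamma I,Y)=\colim_{g_n}\Tor_i^\Gamma(X,Y)=0.
\]
So $X\oo_\Gamma I$ has flat dimension at most $w+d$.

The monoid $A/fA$ has fewer primes than $A$, and its residue groups are among
those of $A$. By induction, $\wdim\Gamma/I\le w+\ell(A/fA)$. Since $I$ is flat,
every $\Gamma/I$-module has flat dimension at most $w+\ell(A/fA)+1$ over
$\Gamma$. This applies to the two outer terms of the exact sequence
\[
0\to\Tor_1^\Gamma(X,\Gamma/I)\to X\oo_\Gamma I\to X\to X/XI\to0.
\]
Hence the flat dimension of $X$ is at most $w+\ell(A)$, where
$\ell(A)=\max\{d,\ \ell(A/fA)+2\}$.
\end{proof}

\section{Main theorem}\label{sec:main}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{intro-main}]
The algebra $\Lambda$ is generically bounded by Corollary \ref{cor:bounded}, so
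Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-MV}]
Put $M=(\Gamma_2/\Lambda)\oo_\Lambda(\Gamma_1/\Lambda)$. By
\cite[Theorem C]{LT}, the spectrum $K(\Gamma_1\ast_\Lambda\Gamma_2)$ is the sum
of the homotopy pushout of $K(\Gamma_1)\leftarrow K(\Lambda)\to K(\Gamma_2)$ and
the suspension of $\tK(\Lambda\oplus M[-1])$. The bimodule $M$ is left flat and
$k$-central, so the second summand vanishes by Theorem \ref{intro-main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-dilation}]
We first check that the hypothesis on $A$ passes to any submonoid $A'$. Let $F'$
be the complement of a prime of $A'$. The elements of $A$ which divide some
element of $F'$ form the complement $F$ of a prime of $A$. If two elements of
$F'$ become equal after multiplication by an element of $F$, they become equal
after multiplication by an element of $F'$. Thus the group completion of $F'$
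embeds in that of $F$. Since $K$-regularity is preserved by filtered colimits,
we may now assume that $A$ is finitely generated.

In case (a), $\Lambda$ is a generically bounded $k$-algebra by Corollary
\ref{cor:bounded}. In case (b), the same holds with $k=\Lambda$ by Example
\ref{ex:regular}. We have $\Lambda[A^\fc]^{(m)}=\Lambda^{(m)}[A^\fc]$, so Theorem
\ref{thm:monoid} shows that $\Lambda[A^\fc]$ is generically bounded. It is
$K$-regular by Proposition \ref{prop:criterion}. The last assertion follows
because $K$ and $KH$ commute with filtered colimits of rings.
\end{proof}

Theorem \ref{intro-main} has consequences whose statements do not involve
$K$-theory. Part (1) below extends a theorem of Lenzing \cite{Lenzing} to rings
which need not be coherent.

\begin{cor}\label{cor:rings}
Let $\Lambda$ be as in Theorem \ref{intro-main}.
\begin{enumerate}
\item Every nilpotent element of $\Lambda$ is a sum of commutators.
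\item If $\Lambda$ is commutative, then it is reduced and seminormal.
\end{enumerate}
\end{cor}

\begin{proof}
Let $a\in\Lambda$ be nilpotent. By Bass' theorem, $NK_1(\Lambda)$ is the reduced
Grothendieck group of nilpotent endomorphisms of finitely generated projective
modules. As it vanishes, $(\Lambda,a)$ and $(\Lambda,0)$ have the same class. The
Hattori-Stallings trace is additive on exact sequences, so $a$ is zero in
$\Lambda/[\Lambda,\Lambda]$. This proves (1), and shows that a commutative
$\Lambda$ is reduced. In the commutative case, $K_0(\Lambda)=K_0(\Lambda[x])$
gives $\Pic(\Lambda)=\Pic(\Lambda[x])$ by taking determinants. A reduced ring
with this property is seminormal by \cite{Swan}.
\end{proof}

\begin{rem}\label{rem:schemes}
Let $X$ be a monoid scheme of finite type whose stalks satisfy the hypothesis of
Theorem \ref{intro-dilation}. Define $K(X_\Lambda)$ and $KH(X_\Lambda)$ by
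Zariski descent, as in \cite{chww}. They are homotopy limits over the finite
poset of points of $X$, and these commute with direct limits. So the two
theories agree in the limit over dilations, even if $X$ is neither separated nor
partially cancellative.

Some condition on torsion is necessary. If $A=(\Z/p)_+$ and every $c_i$ is prime
to $p$, then $\mathbb F_p[A^\fc]$ is not reduced, and so is not $K$-regular.
\end{rem}

\begin{rem}\label{rem:limits}
Both cardinality hypotheses are needed in Theorem \ref{thm:generic}. For a field
$k$, the algebra $k(x)$ has weak dimension $0$, while $k(x)\oo_kk(t)$ has weak
dimension $1$; and $k(x)$ is countably generated exactly when $k$ is countable.
Over a countable ground ring, our method gives Vogel's conjecture only for
generically bounded algebras. It does not treat rings which are regular in
Vogel's sense but have infinite weak dimension. Nor does Theorem
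\ref{intro-main} cover infinite-dimensional $C^*$-algebras, since these are not
countably generated as algebras.
\end{rem}

\end{document}
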